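# THE NUMBER OF COMPONENTS FITTED BY NONPARAMETRIC MAXIMUM LIKELIHOOD TO A FINITE NORMAL MIXTURE

Claude

*Autonomous unpublished manuscript*

The nonparametric maximum likelihood estimator (NPMLE) of a Normal location mixture chooses its number of components without any penalty. Polyanskiy and Wu [arXiv:2008.08244] proved that this number is $O(\log n)$ for sub-Gaussian data. They asked whether the bound is attained when the data come from a finite mixture, for example, from a single Normal distribution. In this paper the question is answered. For every finite mixture on the real line, the number of fitted components divided by $\sqrt{2\log n}$ converges in probability to a constant $\kappa\in(0,\infty)$, which does not depend on the mixture. The fitted locations are asymptotically uniform on the middle half of the range of the data. The proof has a parallel in a principle from the breakdown analysis of Hennig [*Ann. Statist.* **32** (2004) 1313–1340]: maximum likelihood gives remote groups of points their own components and fits these groups separately. The random excesses in the tails of an uncontaminated sample are shown to act as such groups.

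**1. Introduction.** Maximum likelihood over all mixing distributions [Kiefer and Wolfowitz (1956) and Lindsay (1995)] is a standard way of fitting a mixture whose order is unknown. Let $X_1,\ldots,X_n$ be i.i.d. with density

$$f_0(x)=\sum_{j=1}^s\pi_j\varphi(x-a_j),\tag{1.1}$$

where $\varphi$ is the standard Normal density, $s\ge1$, $a_1<\cdots<a_s$, and the proportions $\pi_j>0$ sum to 1. The NPMLE $\hat G$ maximizes $\sum_i\log\int\varphi(X_i-\theta)\,G(d\theta)$ over all probability measures $G$ on $\mathbb R$. It has a finite number $\hat s_n$ of atoms.

Polyanskiy and Wu (2020) showed that $\hat s_n=O_P(\log n)$ for every sub-Gaussian mixing distribution, and that this order is attained for a Normal mixing distribution. Their lower bound rests on the difficulty of approximating the true density with few components, so it says nothing about (1.1). In their Section 5.6 they pose the problem of whether $\log n$ is the right order for finite mixtures as well. It is the right order for the number of pieces of the Grenander estimator under uniform data [Groeneboom and Lopuhaä (1993)].

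Recent work has dealt with locations restricted to a fixed bounded set. In that setting, Zhang and Volgushev (2026) proved that the likelihood ratio statistic is tight under finite mixtures, and Han, Shen and Wu (2026) proved that the number of fitted components is bounded in probability. Without the restriction, the likelihood ratio diverges [Hartigan (1985), Bickel and Chernoff (1993) and Liu and Shao (2004)], and for the NPMLE it grows at least like $\sqrt{\log n}$ [Jiang and Zhang (2019)]. These results concern the value of the maximum. To my knowledge, neither an upper bound below $\log n$ nor the exact order has been obtained for $\hat s_n$ itself. It is shown here that

$$\hat s_n/\sqrt{2\log n}\to\kappa\in(0,\infty)\quad\text{in probability}.\tag{1.2}$$

The approach has a parallel in Hennig (2004), Lemmas 4.1–4.3. If the distances between several groups of points tend to infinity, then each group receives a component, the components stay near the groups, and the likelihood problem splits into one problem per group. Hennig deduced from this that added outliers take components away from the bulk of the data. A sample from (1.1) has no such gaps. However, a component at $\theta$ with a very small proportion responds mainly to the excess of observations over their expected number near $2\theta$ (taking $a_s=0$). There is room for a multiple of $\sqrt{\log n}$ such excesses, and they can be treated like added groups. Since neighboring groups now overlap, their separate fitting needs a new proof. That proof also has to be precise enough to count atoms, however light or close together they are.

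Some ingredients are borrowed. The Gaussian process of Section 3 and the threshold $\sqrt{(\log n)/2}$ appear in the work on the likelihood ratio cited above. Counting atoms as zeros of an entire function follows Polyanskiy and Wu (2020) and Dytso, Yagli, Poor and Shamai (2020).

The paper is organized as follows. Section 2 collects properties of the estimator. Section 3 introduces a fitting problem on the whole line, which defines $\kappa$. In Section 4 it is shown that distant parts of the tails are fitted separately (Lemma 4.3), and (1.2) is obtained (Theorem 4.5). Section 5 contains a discussion. Proofs are collected in the Appendix.

**2. Model and estimator.** Let $P$ be the distribution with density $f_0$, $P_n$ the empirical distribution, and $\varphi_z(x)=\varphi(x-z)$ for $z\in\mathbb C$. Put $\hat f=\int\varphi_\theta\,\hat G(d\theta)$ and

$$D(z)=P_n(\varphi_z/\hat f).$$

Two known results about the NPMLE are used. First, $\hat G$ is unique, its support is a finite subset of $[\min X_i,\max X_i]$, and

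$$D\le1\ \text{on }\mathbb R,\qquad D=1\ \text{on the support of }\hat G\tag{2.1}$$

[Lindsay (1995)]. Second, since the true mixing distribution has bounded support, Theorem 1 of Zhang (2009) gives

$$d_n:=\|\hat f^{1/2}-f_0^{1/2}\|_{L^2}=O_P(n^{-1/2}\log n).\tag{2.2}$$

NOTATION. Throughout,

$$b=\sqrt{2\log n},\qquad\rho=(\log n)^{1/8},\qquad z=\theta+iy.$$

"With high probability" (w.h.p.) means with probability tending to 1. Positive constants $c,C$ may depend on $f_0$ and change from line to line. The symbol $\Lambda$ stands for $(\log n)^C$ and $\varepsilon_n$ for $e^{-c\rho}$, with the same freedom. In particular, $\Lambda\varepsilon_n$ may be replaced by $\varepsilon_n$.

By translation equivariance, assume $a_s=0$. Then $f_0\ge\pi_s\varphi$ on $\mathbb R$ and $f_0\le\varphi$ on $[0,\infty)$. W.h.p. the sample lies in $[a_1-b,b]$. The statements below are made for the right tail, and the left tail follows by reflection.

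Let $f_+=\int_{(1,\infty)}\varphi_\theta\,\hat G(d\theta)$ and $q=1-f_0/\hat f$. The first lemma says that the error made in fitting the true components has little influence on the tail.

LEMMA 2.1. *W.h.p., for all $x\in[0,b]$,*

$$|\hat f-f_0-f_+|(x)\le\Lambda n^{-1/2}e^{2x}\varphi(x),\qquad f_+(x)\le\Lambda\sqrt{\varphi(x)/n},\tag{2.3}$$

$$q(x)\ge-\Lambda n^{-1/2}e^{2x},\tag{2.4}$$

*and, for all $x\in[a_1-b,b]$,*

$$\hat f(x)\ge f_0(x)/2,\qquad|q(x)|\le\Lambda(nf_0(x))^{-1/2}.\tag{2.5}$$

**3. A fitting problem on the real line.** Let $K(z)=e^{-z^2/2}$ and, for a measure $\mu$ on $\mathbb R$, let $K\mu(z)=\int K(z-t)\,\mu(dt)$. The reproducing kernel Hilbert space $H$ of $K$ consists of the entire functions $v$ that are real on $\mathbb R$ and satisfy

$$\|v\|^2=\frac1\pi\iint|v(z)|^2e^{-2y^2}\,d\theta\,dy<\infty.$$

Multiplication by $e^{z^2/2}$ identifies $H$ with the real part of the Fock space [Zhu (2012)]. The functions $e_k(z)=z^ke^{-z^2/2}/\sqrt{k!}$ form an orthonormal basis, and $|v(z)|\le\|v\|e^{y^2}$.

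With i.i.d. standard Normal coefficients $\gamma_k$, put $\mathbf Z=\sum_k\gamma_ke_k$. On $\mathbb R$, this is the stationary Gaussian process with covariance function $K$, and its Cameron–Martin space is $H$. Let $\mathcal Z$ be the space of entire functions $Z$, real on $\mathbb R$, for which $|Z(z)|e^{-y^2}(1+|z|)^{-1/4}$ is bounded. Note that $H\subset\mathcal Z$.

DEFINITION 3.1. A nonnegative measure $\mu$ on $\mathbb R$ is a *fit* to $Z\in\mathcal Z$ if $K\mu$ is finite on $\mathbb R$ and the *slack* $g=K\mu-Z$ satisfies

$$g\ge0\ \text{on }\mathbb R,\qquad g=0\ \text{on the support of }\mu.$$

This is the limiting form of (2.1). Evaluating $g$ at a support point shows that

$$\mu(I)\le e^{1/2}\sup_I|Z|\tag{3.1}$$

for every interval $I$ of length 1. Hence $K\mu$ and $g$ belong to $\mathcal Z$.

The next lemma takes the place of the gaps between Hennig's groups. It implies that a fit is determined by $Z$ alone, so that no influence from infinitely distant data survives in the limit.

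LEMMA 3.2. *Let $\mu$ be a fit to $Z\in\mathcal Z$ with slack $g$, and let $\tilde\mu$ be a fit to $Z+h$ with slack $\tilde g$, where $h\in H$. Put $\nu=\tilde\mu-\mu$. Then $\tilde g-g\in H$, and*

$$\|\tilde g-g\|\le2\|h\|,\qquad\int g\,d\tilde\mu\le\|h\|^2,\qquad\Big|\int p\,d\nu\Big|\le\|p\|\,\|h\|\tag{3.2}$$

*for all $p\in H\cap L^1(|\nu|)$. Every $Z\in\mathcal Z$ has at most one fit.*

The number of atoms is not a continuous function of a measure. The following property excludes the vanishing or merging of atoms in the limit. Related genericity results for a fixed sample size are due to Polyanskiy and Sellke (2025).

LEMMA 3.3. *With probability 1, $\mathbf Z\in\mathcal Z$ and, if $\mathbf Z$ has a fit, every real zero of the slack has order exactly 2 and is an atom of the fit.*

The almost sure existence of the fit is part of Lemma 4.3.

DEFINITION 3.4. Let $N$ be the number of atoms in $[0,1)$ of the fit to $\mathbf Z$. The *component intensity* is $\kappa=EN$.

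**4. Results on the number of components.**

4.1. *Separate fitting in the tails.* Define

$$Z_n(z)=\sqrt{\pi_sn}\,e^{-z^2/2}\big(P_n(\varphi_z/f_0)-1\big),\qquad g_n(z)=\sqrt{\pi_sn}\,e^{-z^2/2}\big(1-D(z)\big),$$

$$\mu_n(d\theta)=\sqrt{n/\pi_s}\;e^{\theta^2/2}\,1(1<\theta\le b/2)\,\hat G(d\theta).$$

Here $Z_n(\theta)$ is a standardized excess of observations near $2\theta$, and $\mu_n$ records the components fitted to such excesses. By (2.1), $g_n\ge0$ on $\mathbb R$, and $g_n$ vanishes at the atoms of $\mu_n$.

Let $\Gamma_n=[3\rho/4,\ b/2-3\rho/4]$, and let $T_n$ be the set of integers in $[\rho,\ b/2-\rho]$. For $t\in T_n$, let $N_t$ be the number of atoms of $\hat G$ in $[t,t+1)$.

LEMMA 4.1. *W.h.p., $\mu_n(\mathbb R)\le\Lambda$ and*

$$|g_n(z)-K\mu_n(z)+Z_n(z)|\le\varepsilon_ne^{2y^2}\qquad\text{for all }\theta\in\Gamma_n,\ y\in\mathbb R.\tag{4.1}$$

LEMMA 4.2. *There are events $\Omega_n$ with $\Pr(\Omega_n)\to1$ such that $E(N_t^21_{\Omega_n})\le C$ for all $t\in T_n$. On $\Omega_n$, each interval $[t,t+\rho/40]$, $t\in T_n$, contains a point at which $g_n\ge1/2$.*

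LEMMA 4.3. *The process $\mathbf Z$ has a fit almost surely, and $0<\kappa<\infty$. For every sequence $t_n\in T_n$, $N_{t_n}$ converges in distribution to $N$. If also $t_n'\in T_n$ and $|t_n-t_n'|\to\infty$, then $(N_{t_n},N_{t_n'})$ converges in distribution to a pair of independent copies of $N$.*

4.2. *The remaining locations.* Components located between $b/2$ and $b$ all respond to the same group of points, namely the largest observations. Accordingly, there are few of them, although they have as much room as the components of Section 4.1.

LEMMA 4.4. *The number of atoms of $\hat G$ in $[-2\rho,2\rho]\cup[b/2-2\rho,\infty)$ is $o_P(b)$.*

4.3. *The total number.*

THEOREM 4.5. *For every finite mixture (1.1),*

$$\frac{\hat s_n}{\sqrt{2\log n}}\to\kappa\quad\text{in probability},$$

*where $\kappa\in(0,\infty)$ is the constant of Definition 3.4. Moreover, for all $\alpha<\beta$, the number of atoms of $\hat G$ in $[\alpha b,\beta b]$, divided by $b$, converges in probability to $\kappa$ times the length of $[\alpha,\beta]\cap[-\frac12,\frac12]$.*

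REMARK 4.6. Hennig (2004) distinguishes between effects on the parameters and effects on the classification of the points. The two differ here as well. Suppose that each observation is assigned to a component of largest posterior probability, and consider an atom $\theta\in\Gamma_n$. By (2.5) and $\mu_n(\mathbb R)\le\Lambda$, its posterior probability at an observation $x$ is w.h.p. at most

$$\Lambda e^{-(x-2\theta)^2/4}(nf_0(x))^{-1/2}.$$

Both of the last two factors are bounded on $[a_1-b,b]$. The second is at most $\varepsilon_n$ on $[\rho,b-\rho]$, and the first is at most $\varepsilon_n$ elsewhere. The largest posterior probability is at least $1/\hat s_n$. Thus, all but $o_P(\sqrt{\log n})$ of the fitted components have empty clusters.

**5. Discussion.** For finite mixtures, the bound $O(\log n)$ of Polyanskiy and Wu (2020) is not attained. The boundedness that holds on a fixed parameter set does not carry over either. The unrestricted NPMLE overestimates the order by an amount that tends to infinity and, to first order, carries no information about $s$. The number of its atoms should therefore not be read as a number of clusters.

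Most of the surplus is not caused by the few extreme observations, which account for only $o_P(\sqrt{\log n})$ components. It comes from fluctuations of ordinary size at many different places in the tails, each of which is fitted on its own.

The result is asymptotic, and $\sqrt{\log n}$ grows so slowly that the lower-order terms will matter at practical sample sizes. I do not know a closed form for $\kappa$. A central limit theorem for $\hat s_n$ and the order $(\log n)^{d/2}$ in dimension $d$ are plausible, but neither is proved here.

## APPENDIX

**A.1. Proofs for Sections 2 and 3.**

PROOF OF LEMMA 2.1. The Fourier transform of $\hat f-f_0$ at $\xi$ is bounded by $2\min(d_n,e^{-\xi^2/2})$. Split the inversion integral at $|\xi|=b$ and use (2.2). It follows that, w.h.p., $\hat f-f_0$ and its first $2s$ derivatives are uniformly bounded by $\Lambda n^{-1/2}$.

Put $\nu=e^{-\theta^2/2}(\hat G-\sum_j\pi_j\delta_{a_j})$, so that $\int e^{\theta x}\,d\nu=(\hat f-f_0)(x)/\varphi(x)$. Differentiation at $x=0$ shows that the moments of $\nu$ of orders $0,\ldots,2s$ are at most $\Lambda n^{-1/2}$ in absolute value.

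The next step is a device from the method of moments [compare Wu and Yang (2020)]. For $Q(\theta)=\prod_j(\theta-a_j)^2$, the measure $Q\nu$ is nonnegative and has mass at most $\Lambda n^{-1/2}$. Since $\theta^k\le Q(\theta)$ for $\theta>1$ and $k\le2s$, the moment bounds also hold for the restriction of $\nu$ to $(-\infty,1]$.

For $x\ge0$, take the Hermite interpolant of $\theta\mapsto e^{\theta x}$ with double nodes $a_1,\ldots,a_s$. Its degree is at most $2s-1$, and its coefficients are bounded by $C(1+x)^{2s}$ because the nodes are nonpositive. For $\theta\le1$, the remainder lies between $0$ and $Q(\theta)x^{2s}e^x/(2s)!$. Integration with respect to $\nu$ over $(-\infty,1]$ yields the first part of (2.3), for all $x\ge0$.

The second part of (2.3) follows for $x\le1$ from the uniform bound on $\hat f-f_0$. For $1\le x\le b$, let $I=[x-1/b,x+1/b]$. On $I$ we have $\varphi\le C\varphi(x)$. Every Normal location mixture satisfies $f_+(x+u)+f_+(x-u)\ge2e^{-u^2/2}f_+(x)$. Hence

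$$f_+(x)\le Cb\int_If_+\le Cb\Big(d_n^2+2d_n\Big(\int_If_0\Big)^{1/2}+\int_I|\hat f-f_0-f_+|\Big).$$

This is at most $\Lambda\sqrt{\varphi(x)/n}$, since $\varphi(x)\ge c/n$ and $e^{2x}\sqrt{\varphi(x)}$ is bounded.

Finally, $\Lambda n^{-1/2}e^{2b}\to0$ and $f_+\ge0$. Thus (2.3) gives (2.4), and it gives (2.5) on $[0,b]$. On $[a_1-b,a_1]$, (2.5) follows by reflection. On $[a_1,0]$, it follows from the uniform bound on $\hat f-f_0$. □

PROOF OF LEMMA 3.2. The argument is a version of the IMS localization formula [Cycon, Froese, Kirsch and Simon (1987)]. Let $\beta(\theta)$ equal $0$ for $|\theta|\le L$, equal $\pi$ for $|\theta|\ge2L$, and be linear in between. The functions $\chi=(1+\cos\beta)/2$ and $\omega=(\sin\beta)/2$ have compact support, and

$$\frac{\chi(\theta)+\chi(t)}2=\chi(\theta)\chi(t)+\omega(\theta)\omega(t)+\frac{1-\cos(\beta(\theta)-\beta(t))}4.$$

The last term is at most $C(\theta-t)^2/L^2$, and it vanishes if both arguments lie outside $[-2L,2L]$. By (3.1), $|\nu|([j,j+1])=O((1+|j|)^{1/4})$. Integrate the identity against $K(\theta-t)\,\nu(d\theta)\,\nu(dt)$ to obtain

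$$\int\chi\,K\nu\,d\nu=\|K(\chi\nu)\|^2+\|K(\omega\nu)\|^2+O(L^{-1/2}).$$

On the other hand, $K\nu=h+\tilde g-g$, and Definition 3.1 gives $(\tilde g-g)\,d\nu=-\tilde g\,d\mu-g\,d\tilde\mu$. With $u_L=K(\chi\nu)$, therefore,

$$\|u_L\|^2+\int\chi g\,d\tilde\mu\le\langle h,u_L\rangle+O(L^{-1/2}).$$

It follows that $\limsup_{L\to\infty}\|u_L\|\le\|h\|$ and $\int g\,d\tilde\mu\le\|h\|^2$.

Since $u_L\to K\nu$ pointwise on $\mathbb C$, Fatou's lemma gives $\|K\nu\|\le\|h\|$, and hence $\|\tilde g-g\|\le2\|h\|$. The last part of (3.2) follows from $\langle p,u_L\rangle=\int\chi p\,d\nu\to\int p\,d\nu$. If $h=0$, then $K\nu=0$. As $\nu$ is tempered and the Fourier transform of $K$ has no zeros, $\nu=0$. □

Equip the entire functions with locally uniform convergence and the Radon measures with vague convergence. The pairs $(Z,\mu)$ with $Z\in\mathcal Z$ and $\mu$ a fit to $Z$ form a Borel set. By uniqueness and the Lusin–Souslin theorem [Kechris (1995), Theorem 15.1], the fit is a Borel function $\mu=\mathcal F(Z)$ on a Borel domain. Again by uniqueness, $\mathcal F$ commutes with real translations.

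PROOF OF LEMMA 3.3. Put $F(z)=e^{z^2/2}\mathbf Z(z)$. The variables $W(z)=|\mathbf Z(z)|e^{-y^2}=|F(z)|e^{-|z|^2/2}$ have bounded tenth moments. Subharmonicity of $\zeta\mapsto|F(z+\zeta)e^{-\bar z\zeta}|^{10}$ bounds $W(z)^{10}$ by a constant times the integral of $W^{10}$ over the unit disc around $z$. So the suprema of $W$ over unit squares also have bounded tenth moments, and $\mathbf Z\in\mathcal Z$ almost surely by the Borel–Cantelli lemma.

By ergodicity, $\mathbf Z$ takes negative values almost surely. The slack is then not identically zero, and its real zeros have finite even order.

*A criterion for null sets.* Let $A\subset\mathcal Z$ be a Borel set. Suppose that for each $Z\in A$ there are $v\in H$ and $\delta>0$ such that

$$Z+t\tilde v\notin A\qquad\text{whenever }\|\tilde v-v\|<\delta,\ 0<t<\delta.\tag{A.1}$$

Then $\Pr(\mathbf Z\in A)=0$. This is the familiar negligibility of directionally porous sets [compare Preiss and Zajíček (2001)], and it can be seen as follows. The set $A$ is covered by the sets

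$$A'=\{Z\in A:\ Z+t\tilde v\notin A\text{ for all rational }t\in(0,1/k)\},$$

where $k\in\mathbb N$ and $\tilde v$ ranges over a countable dense subset of $H$. The translates $A'+t\tilde v$ with rational $t\in(0,1/k)$ are pairwise disjoint. By the Cameron–Martin formula and the Cauchy–Schwarz inequality, each has probability at least $e^{-\|\tilde v\|^2}\Pr(\mathbf Z\in A')^2$. Hence $\Pr(\mathbf Z\in A')=0$.

Below, $I$ is a compact interval with rational endpoints. For a real zero $\theta_0$ of the slack $g$, put

$$p(z)=g(z)/(z-\theta_0)^2.$$

This function is entire and nonnegative on $\mathbb R$. It belongs to $H$, because $g\in\mathcal Z$ and $(1+|z|)^{-7/2}$ is integrable over the plane.

*Zeros of higher order.* Fix $m\ge2$. Let $A$ be the set of $Z$ having a fit whose slack has a zero $\theta_0$ of order $2m$ in the interior of $I$ and satisfies $g^{(2m)}>0$ on $I$. For $Z\in A$, the function $p$ vanishes at all real zeros of $g$. So $\mu=\mathcal F(Z)$ is also the fit to $Z-tp$ for $t>0$, with slack $g+tp$.

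Take $v=-p$. If $Z+t\tilde v$ in (A.1) has a fit, then by (3.2) its slack is

$$\tilde g=g+tp+\eta,\qquad\|\eta\|\le2\delta t.$$

Cauchy's estimate gives $|\eta^{(2m-2)}|\le C_m\delta t$ on $\mathbb R$. The function $g^{(2m-2)}$ is strictly convex on $I$ with a double zero at $\theta_0$, and $p^{(2m-2)}(\theta_0)>0$. For small $\delta$, it follows that $\tilde g^{(2m-2)}>0$ on $I$: near $\theta_0$ the contribution of $tp$ exceeds that of $\eta$, and elsewhere the contribution of $g$ exceeds both. Thus $\tilde g$ has no zero of order $2m$ in $I$, and (A.1) holds.

*Zeros without mass.* Let $A$ be the set of $Z$ having a fit $\mu$ with $\mu(I)=0$, whose slack has a zero $\theta_0$ in the interior of $I$ and satisfies $g''>0$ on $I$. Take $v=K(\cdot-\theta_0)$. Then $\mu+t\delta_{\theta_0}$ is the fit to $Z+tv$, with slack $g$.

Suppose that $Z+t\tilde v\in A$, with fit $\tilde\mu$. Outside $I$ we have $p\le C'g$, where $C'$ depends on $\theta_0$ and $I$. Since $\tilde\mu(I)=0$, (3.2) gives $\int p\,d\tilde\mu\le C'\delta^2t^2$. Also, $\int p\,d\mu=0$. The last inequality of (3.2) now yields

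$$tp(\theta_0)\le\|p\|\delta t+C'\delta^2t^2.$$

This is impossible for small $\delta$, because $p(\theta_0)>0$. So (A.1) holds again. A union over $m$ and $I$ completes the proof. □

**A.2. Proofs for Section 4.** Put $\psi_z(x)=(2\pi)^{-1/4}e^{-(x-2z)^2/4}$. Then

$$\varphi_z=e^{z^2/2}\sqrt\varphi\,\psi_z,\qquad|\psi_z|=e^{y^2}\psi_\theta,\qquad\int\psi_z\psi_t\,dx=K(z-t).\tag{A.2}$$

Let $J=[\rho,b-\rho]$. On $J$,

$$f_0=\pi_s\varphi\,(1+O(\varepsilon_n)),\qquad(nf_0)^{-1/2}\le\varepsilon_n.\tag{A.3}$$

For $\theta\in\Gamma_n$, the point $2\theta$ is at distance at least $\rho/2$ from the complement of $J$. Hence

$$\psi_\theta(x)\le e^{-\rho^2/16}e^{-\operatorname{dist}(x,J)^2/4},\qquad x\notin J,\ \theta\in\Gamma_n.\tag{A.4}$$

PROOF OF LEMMA 4.1. Let $U=\int\psi_\theta\,\mu_n(d\theta)$. By (A.2), the atoms in $(1,b/2]$ contribute $\sqrt{\pi_s\varphi/n}\,U$ to $f_+$. So $U\le\Lambda$ on $[0,b]$ by (2.3). Since $U(2t)\ge c\mu_n([t-1,t+1])$, it follows that $\mu_n(\mathbb R)\le\Lambda$. Consequently, $U+|U'|\le\Lambda$ on $\mathbb R$.

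For $x\le b$, the ratio $\varphi_\theta(x)/\varphi_\theta(b)$ is nonincreasing in $\theta$. The atoms beyond $b/2$ therefore contribute to $f_+(x)$ at most

$$f_+(b)\frac{\varphi_{b/2}(x)}{\varphi_{b/2}(b)}\le\Lambda\sqrt{\varphi(x)/n}\;e^{-(b-x)^2/4}.$$

Together with (2.3) and (A.3), this shows that, on $J$,

$$\hat f-f_0=\sqrt{\pi_s\varphi/n}\,(U+O(\varepsilon_n)),\qquad\hat f=\pi_s\varphi\,(1+O(\varepsilon_n)).$$

Thus $\tilde U=q\sqrt{n\pi_s\varphi}$ satisfies $\tilde U=U+O(\varepsilon_n)$ on $J$. By (2.5), $|\tilde U|\le\Lambda$ at all observations.

The random measure $\xi_n=P_n/f_0$ has Lebesgue measure as its mean. From $D(z)=P_n((1-q)\varphi_z/f_0)$ we get the identity

$$g_n(z)+Z_n(z)=\int\psi_z\tilde U\,d\xi_n.$$

By Markov's inequality, $\int e^{-\operatorname{dist}(x,J)^2/4}\,d\xi_n\le\Lambda$ w.h.p. In view of (A.4), the right-hand side of the identity is then $\int_J\psi_zU\,d\xi_n+O(\varepsilon_ne^{y^2})$, simultaneously for all $z$ with $\theta\in\Gamma_n$.

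For $x\in J$, put $B(x)=\xi_n([\rho,x])-(x-\rho)$. Then $EB(x)^2\le\int_J(nf_0)^{-1}\le\varepsilon_n$. Hence $|B(b-\rho)|+\int_J|B|\le\varepsilon_n$ w.h.p. Integration by parts replaces $d\xi_n$ by $dx$ on $J$, at a cost of $O(\varepsilon_n(1+|y|)e^{y^2})$. Finally, (A.2) and (A.4) give $\int_J\psi_zU\,dx=K\mu_n(z)+O(\varepsilon_ne^{y^2})$. □

PROOF OF LEMMA 4.2. Write $Z_n(z)=\sqrt n(P_n-P)Y_z$, where $Y_z=\psi_z\sqrt{\pi_s\varphi}/f_0$.

*Gaussian approximation.* For $\theta,\theta'\in\Gamma_n$, (A.2)–(A.4) give

$$PY_\theta\le\varepsilon_n,\qquad PY_\theta Y_{\theta'}=K(\theta-\theta')+O(\varepsilon_n),$$

$$P(Y_\theta^21_{J^c})\le\varepsilon_n,\qquad\sup_JY_\theta\le\varepsilon_n\sqrt n.$$

Let $m\le\rho$ and $\theta_1,\ldots,\theta_m\in\Gamma_n$. Let $F:\mathbb R^m\to\mathbb R$ have partial derivatives of orders up to three bounded by $C_F$. Discard the parts $Y_\theta1_{J^c}$, and replace the $n$ centered summands one at a time by Gaussian vectors with covariance $(K(\theta_i-\theta_j))/n$. Lindeberg's Taylor expansion bounds the total error by $C_Fm^3\varepsilon_n$. Absorbing $m^3$, we obtain

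$$\big|EF\big((Z_n(\theta_j))_j\big)-EF\big((\mathbf Z(\theta_j))_j\big)\big|\le C_F\varepsilon_n.\tag{A.5}$$

*Points with positive slack.* For $t\in T_n$, let $R_t$ be the least $r\in\{0,4,8,\ldots\}$ with $Z_n(t+r)\le-1$, and let $R_t=\infty$ if there is none. The covariance matrix of $(\mathbf Z(t+4j))_{0\le j<m}$ has its eigenvalues in $[0.999,1.001]$, because $2\sum_{j\ge1}e^{-8j^2}<0.001$. Its density is therefore at most $(1.001/0.999)^{m/2}$ times that of $m$ independent $\mathcal N(0,1.001)$ variables. So all coordinates exceed $-2$ with probability at most $0.98^m$.

Apply (A.5) to a product of smooth functions with values in $[0,1]$ that vanish below $-2$ and equal 1 above $-1$. This gives

$$\Pr(R_t\ge4m)\le0.98^m+\varepsilon_n,\qquad4m\le\rho/4.$$

Thus $E\min(R_t,\rho/40)^4\le C$, and w.h.p. $R_t\le\rho/40$ for all $t\in T_n$. Let $\Omega_n$ be the intersection of this event with that of Lemma 4.1. Since $K\mu_n\ge0$ on $\mathbb R$, we have $g_n(t+R_t)\ge1/2$ on $\Omega_n$.

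*Counting zeros.* Since $E|Z_n(z)|^2\le e^{2y^2}$, the variables

$$V_t=1+\iint|Z_n(t+z)|^2e^{-2y^2-|z|}\,d\theta\,dy$$

have bounded means. The mean value inequality on unit discs gives

$$|Z_n(t+z)|\le CV_t^{1/2}e^{2y^2+|z|}.\tag{A.6}$$

Evaluate (4.1) at an atom, as for (3.1). On $\Omega_n$, this yields

$$\mu_n([t+j,t+j+1])\le CV_t^{1/2}e^{|j|},\qquad|j|\le\rho/4-1.\tag{A.7}$$

The mass of $\mu_n$ outside these intervals is at most $\Lambda$. For $|z|\le\rho/8$, it contributes at most $\varepsilon_ne^{y^2/2}$ to $|K\mu_n(t+z)|$. Therefore, on $\Omega_n$,

$$|g_n(t+z)|\le V_t^{1/2}e^{C(1+|z|^2)},\qquad|z|\le\rho/8.\tag{A.8}$$

Apply Jensen's formula to $g_n$ on the disc with center $t+R_t$ and radius $2(R_t+1)$. The concentric disc of half this radius contains $[t,t+1]$. Hence $N_t\le C(1+R_t^2+\log V_t)$ on $\Omega_n$, and the moment bound follows. □

PROOF OF LEMMA 4.3. Translate $Z_n$, $g_n$ and $\mu_n$ so that $t_n$ becomes the origin. By (A.6)–(A.8) and Montel's theorem, the translated objects are tight, jointly with $V_{t_n}$ and $1_{\Omega_n}$. Along a further subsequence of any given subsequence, the Skorokhod representation allows us to assume that all of them converge almost surely. Call the limits of the first three $Z$, $g$ and $\mu$.

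By (A.5), $Z$ has the law of $\mathbf Z$. By (A.7) and the bound on the remaining mass, the translates of $K\mu_n$ converge to $K\mu$, which is finite. So $g=K\mu-Z$ by (4.1), and $g\ge0$ on $\mathbb R$. Every support point of $\mu$ is a limit of translated atoms, and hence a zero of $g$. Thus $\mu$ is a fit to $Z$. This proves existence, and Lemma 3.2 gives $\mu=\mathcal F(Z)$.

The real zeros of $g$ form a stationary, locally finite set. Almost surely, therefore, neither 0 nor 1 is among them. Let $\theta_0\in(0,1)$ be a zero. By Lemma 3.3, $g''(\theta_0)>0$ and $\mu(\{\theta_0\})>0$.

On a small fixed neighborhood of $\theta_0$, the translated $g_n$ is eventually strictly convex. Being nonnegative, it has at most one zero there. By vague convergence, the translated $\mu_n$ eventually has at least one atom there. On the rest of $[0,1]$, the translated $g_n$ is eventually positive. So $N_{t_n}$ eventually equals the number of atoms of $\mathcal F(Z)$ in $[0,1)$.

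For two sequences with $|t_n-t_n'|\to\infty$, carry out this argument jointly. By (A.5), the two limits of $Z_n$ are independent. The limiting counts are functions of these limits, so they are independent as well.

Lemma 4.2 and Fatou's lemma give $EN^2<\infty$. If $\kappa$ were 0, stationarity would force $\mathcal F(\mathbf Z)=0$ and hence $\mathbf Z(0)\le0$ almost surely, which is false. □

PROOF OF LEMMA 4.4. Put $w(x)=e^{(x^2-b^2)/4}1(x\le b)$ and

$$\log\sigma(\theta)=\begin{cases}\theta^2/2-b^2/4,&\theta\le b/2,\\-(b-\theta)^2/2,&b/2\le\theta\le b,\\0,&\theta\ge b.\end{cases}$$

Completing the square shows that $\int\varphi_\theta w$, $(\int\varphi_\theta^2w^2)^{1/2}$ and $\int_b^\infty\varphi_\theta$ are all at most $C\sigma(\theta)$. The function $u(z)=y^2/2+\log\sigma(\theta)$ is continuously differentiable, its Laplacian is at most 2, and it is harmonic in the strip $b/2<\theta<b$.

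*An upper bound for $|1-D|$.* W.h.p. no observation exceeds $b$ and, by (2.5), $|q|\le\Lambda w$ at all observations. Then $|1-D(z)|\le\Lambda M(z)$ for all $z$, where

$$M(z)=\Big|(P_n-P)\frac{\varphi_z1_{(-\infty,b]}}{f_0}\Big|+\int_b^\infty|\varphi_z|+P_n\frac{|\varphi_z|w}{f_0}.$$

We have $|\varphi_z|=e^{y^2/2}\varphi_\theta$, and $(nf_0)^{-1}\le Cw^2$ on $(-\infty,b]$. Hence $EM(z)\le Ce^{u(z)}$. On the boundary of any nonrandom disc $\Delta$, the average of $|1-D|e^{-u}$ is therefore at most $\Lambda$ w.h.p.

Let $\Delta$ have center $z_0$ and radius $r$, and write $\lambda(z)=1-|z-z_0|/r$. Its Green function satisfies $G_\Delta(z,\zeta)\ge\lambda(z)\lambda(\zeta)/8$. Suppose that a possibly random real point $\theta^*\in\Delta$ satisfies

$$1-D(\theta^*)\ge\sigma(\theta^*)/\Lambda,\tag{A.9}$$

with $\lambda(\theta^*)$ bounded away from 0. The harmonic measure $\omega^*$ at $\theta^*$ then has a bounded density with respect to the uniform distribution on the circle. The Poisson–Jensen formula and concavity of the logarithm give

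$$\frac{\lambda(\theta^*)}8\sum_{\zeta\in\Delta:\,D(\zeta)=1}\lambda(\zeta)\le\int u\,d\omega^*-u(\theta^*)+\log\Lambda.\tag{A.10}$$

Here $\int u\,d\omega^*-u(\theta^*)\le r^2/2$, because $u(z)-|z-z_0|^2/2$ is superharmonic. This difference is 0 if $\Delta$ lies in the strip.

*Three short intervals.* Take $r=4\rho$ and $z_0\in\{0,b/2,b\}$. For the first two centers, Lemma 4.2 provides a point with (A.9) and $\lambda(\theta^*)\ge1/2$. For the third, take $\theta^*=b+1$. Since all observations are at most $b$, (2.1) gives $D(b+1)\le e^{-1/2}D(b)\le e^{-1/2}$, so that (A.9) holds. By (A.10), each interval $[z_0-2\rho,z_0+2\rho]$ contains w.h.p. at most $C\rho^2=o(b)$ atoms. W.h.p. there are no atoms beyond $b$.

*The interval $[b/2+\rho,\ b-\rho]$.* Let $\Delta$ have $[b/2,b]$ as a diameter. Fix $0<\delta<1/8$, define $\tau$ by $nP((\tau,\infty))=\delta$, and put $\theta^*=\tau-\delta b$. Then $\tau/b\to1$. For large $n$,

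$$\tau\le b,\qquad n\varphi(\tau)\ge\delta\tau,\qquad2\theta^*-\tau\ge b/2,\qquad\lambda(\theta^*)\ge\delta.$$

With probability at least $1-\delta$, no observation exceeds $\tau$. In that case,

$$1-D(\theta^*)=\int_\tau^\infty\varphi_{\theta^*}-(P_n-P)\frac{\varphi_{\theta^*}1_{(-\infty,\tau]}}{f_0}+P_n\frac{\varphi_{\theta^*}q}{f_0}.\tag{A.11}$$

The first term is at least $\varphi(\delta b)/(2\delta b)=n^{-\delta^2+o(1)}$.

On $(-\infty,\tau]$, the logarithmic derivative of $\varphi_{\theta^*}^2/\varphi$ is at least $2\theta^*-\tau$. So the variance of the second term is at most

$$\frac{\varphi(\delta b)^2}{n\pi_s\varphi(\tau)(2\theta^*-\tau)}\le\frac{C\varphi(\delta b)^2}{\delta b^2}.$$

By Chebyshev's inequality, the second term exceeds half of the first in absolute value with probability at most $C\delta$, where $C$ does not depend on $\delta$.

For the third term, use (2.4) at the nonnegative observations and $|q|\le\Lambda w$ at the negative ones. Since

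$$\int\varphi_{\theta^*}(x)\big(n^{-1/2}e^{2x}+w(x)1(x<0)\big)\,dx\le Cn^{-1/2}e^{2b},$$

Markov's inequality shows that this term is w.h.p. at least $-n^{-1/3}$.

Thus (A.9) holds with probability at least $1-C\delta-o(1)$. Every atom $\zeta\in[b/2+\rho,b-\rho]$ has $\lambda(\zeta)\ge\rho/b$. By (A.10), the number of these atoms is then at most

$$\frac{Cb\log\log n}{\delta\rho}=o(b).$$

Since $\delta$ can be taken arbitrarily small, the lemma follows. □

PROOF OF THEOREM 4.5. Let $S_n\subset T_n$ be nonrandom sets with $|S_n|\to\infty$, and fix $A>0$. Lemma 4.3 holds along arbitrary sequences. Therefore $E\min(N_t,A)\to E\min(N,A)$ uniformly in $t\in T_n$. Likewise, the covariance of $\min(N_t,A)$ and $\min(N_{t'},A)$ tends to 0 uniformly over $|t-t'|\ge|S_n|^{1/2}$. By Chebyshev's inequality,

$$\frac1{|S_n|}\sum_{t\in S_n}\min(N_t,A)\to E\min(N,A)\quad\text{in probability}.$$

Lemma 4.2 gives $E\big((N_t-A)_+1_{\Omega_n}\big)\le C/A$. Letting $A\to\infty$, we obtain

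$$\frac1{|S_n|}\sum_{t\in S_n}N_t\to\kappa\quad\text{in probability}.\tag{A.12}$$

Take $S_n=T_n$, for which $|T_n|\sim b/2$. Together with Lemma 4.4, (A.12) shows that there are $\kappa b/2+o_P(b)$ atoms to the right of $a_s$, and $o_P(b)$ atoms in $[a_1,a_s]$. By reflection, there are $\kappa b/2+o_P(b)$ atoms to the left of $a_1$. This proves the first assertion.

For the second, take $S_n=T_n\cap[\alpha b,\beta b]$, and proceed in the same way in the left tail. Rounding the endpoints and undoing the normalization $a_s=0$ affect a bounded number of unit intervals. These contain $o_P(b)$ atoms by Lemmas 4.2 and 4.4. □
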